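\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\defeq}{\stackrel{\mathrm{def}}{=}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

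\title[Transport around a bend characterizes Chern insulators]{Robust transport around a bend\\ characterizes Chern insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the topological protection of edge transport. Take a periodic, finite-range, connected Hamiltonian on $\Z^2$ and add a Cauchy random potential of any strength. Cut out a waveguide of width $W$, with a right-angle bend and arms of length $L$. At every energy, one of two things happens. Either the bulk is exponentially localized with Chern number $\nu\neq0$, and the Landauer conductance of the guide is close to $|\nu|$ for $W^K\le L\le \ee^{cW}$. Or the mean conductance is at most $\exp(-L/W^K)$ for $L\ge W^K$. We assume no spectral gap, no localization and no time-reversal symmetry. In particular, transmission over distances superpolynomial in the width forces both Anderson localization of the bulk and a nonzero Chern number.
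\end{abstract}

\maketitle

\section{Introduction}

A wave launched along the edge of a topological insulator goes around corners and defects instead of coming back. The usual mathematical explanations run from the bulk to the edge. They assume that the bulk insulates and has a nonzero index, and they deduce transport. A recent example is the theorem of Drouot \cite{Dr26}: the edge state of a gapped Dirac operator passes a bend in the domain wall with a transmission coefficient of modulus one.

Experiments run in the opposite direction. One observes that a bent, imperfect waveguide transmits, and one concludes that the medium is topological. To justify this inference, all other mechanisms must be excluded. The main obstacle is that the bulk need not insulate. It may be critical, as it is between two quantum Hall plateaus, and then it has no index and very little is known about its Green function.

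This paper proves the inference for lattice models with Cauchy disorder. A bent guide transmits over distances superpolynomial in its width if and only if the bulk is a Chern insulator at the given energy.

\subsection{The model}

A \emph{cell} is a point of $\Z^2$, and each cell carries $m$ \emph{sites}. For a site $x$, we write $(x_1,x_2)$ for its cell, and $|x-y|$ is the $\ell^\infty$ distance between cells. A set of cells is identified with the set of its sites.

Let $H_0$ be a selfadjoint, $\Z^2$-periodic operator on $\ell^2(\Z^2,\mathbb C^m)$, with $H_0(x,y)=0$ for $|x-y|>1$. Any periodic finite-range operator has this form after enlarging the cell. We assume that $H_0$ does not split into decoupled layers:
\begin{equation}\label{eq:conn}
\begin{gathered}
\text{for some $W_0\ge2$, the graph with edges $\{x,y\}$, $H_0(x,y)\ne0$,}\\
\text{is connected on $\Z\times[1,W_0]$ and on $[1,W_0]\times\Z$.}
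\end{gathered}
\end{equation}
The Haldane model and the Hofstadter model with rational flux are examples. The bulk Hamiltonian is
\[
H\defeq H_0+V,\qquad (V\psi)(x)=v_x\psi(x),
\]
where the $v_x$ are independent, with density $\frac1\pi\frac{\lambda}{v^2+\lambda^2}$. The strength $\lambda>0$ is arbitrary.

An energy $E\in\R$ lies in a \emph{mobility gap} if, for some $p\in(0,1)$ and $C,c>0$,
\begin{equation}\label{eq:mob}
\sup_{\eta>0}\Ex\big|(H-E-i\eta)^{-1}(x,y)\big|^p\le C\ee^{-c|x-y|}.
\end{equation}
In that case $P=\1_{(-\infty,E)}(H)$ satisfies $\Ex|P(x,y)|\le C\ee^{-c|x-y|}$, and the Chern number
\begin{equation}\label{eq:chern}
\nu\defeq2\pi i\tr P\big[[P,\1_{x_1>0}],[P,\1_{x_2>0}]\big]
\end{equation}
is almost surely equal to a deterministic integer \cite{BES94,AG98,EGS05}. We call $H$ a \emph{Chern insulator at $E$} if $E$ lies in a mobility gap and $\nu\ne0$.

The bent guide of width $W$ and arm length $L\ge4W$ is
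\begin{equation}\label{eq:bent}
X\defeq\{x:1\le t(x)\le W\},\qquad t(x)\defeq\min(x_2,L+1-x_1).
\end{equation}
It consists of a sample $A=X\cap[1,L]^2$, an input lead $\LL=X\cap\{x_1\le0\}$ and an output lead $\RR=X\cap\{x_2>L\}$. The sample is disordered. Each site of the leads is coupled to a reservoir, modelled by the potential $-i\lambda$. With $H_X$ the restriction of $H_0$ to $X$, the Landauer conductance is
\begin{equation}\label{eq:landauer}
T(W,L)\defeq4\lambda^2\sum_{x\in\LL,\ y\in\RR}|G(y,x)|^2,\qquad
G\defeq\big(H_X-E+V\1_A-i\lambda\1_{X\setminus A}\big)^{-1}.
\end{equation}
It is the sum of the transmission probabilities of all incoming channels.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Fix $H_0$ as above, $\lambda>0$ and $E\in\R$. There exist $K,c>0$ such that the following holds for all large $W$.
\begin{itemize}
\item[(a)] If $H$ is a Chern insulator at $E$, then
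\begin{equation}\label{eq:a}
\Ex\big|T(W,L)-|\nu|\big|\le W^{-1}\qquad\text{for }W^K\le L\le\ee^{cW}.
\end{equation}
\item[(b)] In every other case,
\begin{equation}\label{eq:b}
\Ex\, T(W,L)\le\exp\big(-L/W^K\big)\qquad\text{for }L\ge W^K.
\end{equation}
\end{itemize}
\end{theorem}

The main content is (b). It shows that if $\limsup_{W\to\infty}\Ex\,T(W,W^k)>0$ for every $k\ge2$, then \eqref{eq:mob} holds and $\nu\ne0$. Thus localization of the bulk follows from transport through the guide. The theorem also shows that the propagation length is either at most polynomial or at least exponential in $W$. Finally, the conductance of a long guide is asymptotically an integer at \emph{every} energy, plateau transitions included.

There is a version for straight guides. Define the conductance of a horizontal bar by \eqref{eq:landauer}, with $X=\Z\times[1,W]$, $A=[1,L]\times[1,W]$ and $\RR=X\cap\{x_1>L\}$. Define that of a vertical bar by exchanging the coordinates.

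\begin{theorem}\label{thm:straight}
In case (a), both bars satisfy \eqref{eq:a}. In case (b), for each large $W$, at least one of the two bars satisfies \eqref{eq:b}, and both do if $E$ lies in a mobility gap.
\end{theorem}

If a symmetry exchanges the two bars, as in the Hofstadter model, then both satisfy \eqref{eq:b} in case (b).

\subsection{Strategy of proof}

Averaging a Green function over a Cauchy variable amounts to replacing that variable by $-i\lambda$. So when the sample grows column by column, the reflection matrix seen from $\LL$ is a bounded martingale. A very long sample must then contain a long window in which this martingale hardly moves. Such a window produces almost no backscattering. Section \ref{sec:green} develops this observation, together with a way to join two amplitudes by resampling a few potentials.

Suppose that $E$ is not in a mobility gap. In Section \ref{sec:bulk} we show that waves then cross slabs of the bulk, in both directions, with amplitudes that are only polynomially small. In Section \ref{sec:back} we assume that the guide still transmits, and we place two such crossings in a quiet window. They produce a site $b$ on the upper edge that is fed by $\LL$, and a site $b'$ to its left that emits into $\LL$. By conservation of flux, $b'$ is fed by one of the leads. If this lead is $\LL$, the window backscatters. If it is $\RR$, the route from $\RR$ to $b'$ crosses the route from $\LL$ to $b$. Resampling near the intersection joins them, and the window backscatters again.

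Two points need care. The first is to say what the route of a wave is. We show that the cells which influence an amplitude contain a path. The second is that the two routes might avoid each other by leaving the window. We prevent this with three nested quiet windows.

Section \ref{sec:gap} treats mobility gaps, and Section \ref{sec:end} concludes.

\subsection{Relation to existing work}

Our starting point was the work of Drouot \cite{Dr26}, and that of Ammari and Qiu \cite{AQ26} on bent valley-Hall interfaces. The implication from bulk to edge is well understood. Bulk and edge indices agree in spectral gaps \cite{KRS02,EG02} and in mobility gaps \cite{EGS05}. A nonzero index forces absolutely continuous edge spectrum in a spectral gap \cite{BW22,DSZ24}, and Becker and Yang \cite{BY26} recently extended this to mobility gaps. All these works assume that the bulk insulates. The lower bound in \eqref{eq:a} is a finite-size statement of the same kind.

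The dichotomy was predicted in the physics literature. Kettemann, Kramer and Ohtsuki \cite{KKO04} argued, with numerical support, that the conductance of a long quantum Hall wire jumps between integer values and zero. Theorems \ref{thm:main} and \ref{thm:straight} confirm this picture at fixed energy, as $W\to\infty$.

For the Anderson model on a strip, Bourgain \cite{Bo13} bounded the localization length by $\exp(CW\log^4W)$; see also \cite{BGV15}, and \cite{ABJ10} for the Chalker--Coddington model on a cylinder. Part (a) shows that no polynomial bound can hold for all magnetic models. Part (b) identifies the obstruction. The preprint \cite{OAI26} proves pure point spectrum for the non-magnetic Anderson model on $\Z^2$ with uniform disorder. In contrast, disordered Chern insulators have energies at which dynamical localization fails \cite{PRR26}.

The closest argument that we know of is Li's polynomial bound for classical mirror models on a cylinder \cite{Li20}. It also splits into cases according to the presence of transverse crossings, and it uses crossings and local switches to turn rays back. Here there are no trajectories, and the guide has edges, which can protect transport. We also use Lloyd's averaging identity \cite{Ll69}, the fractional moment method \cite{AM93,ASFH01}, and the Green function formula for the Hall conductance \cite{IM87}. We prove the versions that we need.

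\subsection{Further investigations}

The proof uses the Cauchy law in an essential way, and we do not treat other distributions or continuum operators. Our exponent $K$ depends on $H_0,\lambda,E$ and is far from optimal; in case (b) one expects a propagation length of order at most $W$. It would also be desirable to prove \eqref{eq:b} for both straight bars without a symmetry. This requires excluding a bulk that insulates in one direction only.

\subsection{Notations}
\begin{itemize}
\item $s\defeq1/16$ is a fixed exponent.
\item $C,c>0$ denote constants that may depend on $H_0,\lambda,E$ and may change from line to line. The width $W$ is taken large after all exponents have been fixed.
\item $\Lambda_n(x)$ is the box $\{y:|y-x|\le n\}$.
\item $\Ex_B$ is the average over $(v_x)_{x\in B}$, and $[f]_B\defeq\exp\Ex_B\log|f|$ is the geometric mean. Note that $[fg]_B=[f]_B[g]_B$.
\item An \emph{entry} is a matrix element $G(x,y)$. The \emph{transpose} of a statement is obtained by exchanging the two arguments in every entry.
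\end{itemize}

\section{Green functions with absorption}\label{sec:green}

\subsection{Averaging}

A \emph{system} is a pair $(X,A)$, where $X\subset\Z^2$ and $A$ is a finite set of sites of $X$. The sites of $A$ are \emph{disordered}, the others are \emph{absorbing}, and $\Pi\defeq\1_{X\setminus A}$. The Green function $G$ is given by \eqref{eq:landauer}. For $B\subset A$, we write $G^B$ for the Green function of $(X,A\setminus B)$.

Eliminate the absorbing sites by a Schur complement. Each entry is then a quotient of two polynomials that are affine in each $v_x$, $x\in A$. The denominator does not vanish when all $\Im v_x<0$. Hence $G$ exists almost surely. By Hurwitz's theorem it is holomorphic in $\Im v_x<0$, for almost all values of the other variables. The resolvent identity gives
\begin{equation}\label{eq:ward}
\Im G=\lambda G^*\Pi G=\lambda G\Pi G^*,\qquad [\chi,G]=G[H_X,\chi]G,
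\end{equation}
for any bounded multiplication operator $\chi$. In particular $1+2i\lambda\Pi G\Pi$ is unitary, and $\|\Pi G\Pi\|\le1/\lambda$.

\begin{lemma}\label{lem:avg}
Let $B\subset A$.
\begin{itemize}
\item[(a)] If $f(G)$ is a product of entries and $p>0$, then $|f(G^B)|^p\le[f(G)]_B^p\le\Ex_B|f(G)|^p$.
\item[(b)] If $f(G)$ is an entry between absorbing sites, or $f(G)=(i+\langle\xi,G\xi\rangle)^{-1}$ with $\xi$ finitely supported, then $\Ex_Bf(G)=f(G^B)$.
\item[(c)] If each of $x,y$ is absorbing or lies in $B$, then $\Ex_B|G(x,y)|^{1/2}\le C$.
\item[(d)] If $f$ is a product of at most four entries, then $\Ex_B|f|^s\le C^{|B|}[f]_B^s$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{1.} The map $\omega=(v+i\lambda)/(v-i\lambda)$ sends the lower half-plane to the unit disc, $-i\lambda$ to $0$, and the Cauchy law to the uniform law on the circle. As a function of one variable $\omega_x$, each $f$ above is rational with no pole in the open disc. Working one variable at a time, (a) follows from Jensen's formula and Jensen's inequality. The functions in (b) are bounded, so (b) is the mean value property.

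\textbf{2.} Let $\xi$ be a unit vector supported on $\{x,y\}$, and $\varphi=\langle\xi,G\xi\rangle$. Since $\Im\varphi\ge0$, the function $\Re(\varphi/i)^{1/2}\ge|\varphi/2|^{1/2}$ is nonnegative and harmonic in each variable. By Fatou's lemma, its average is at most its value at $G^B$, which is at most $\lambda^{-1/2}$. Polarization gives (c).

\textbf{3.} For a single Cauchy variable $v$, Jensen's formula gives
\begin{equation}\label{eq:affine}
[\alpha+\beta v]=\max_\pm|\alpha\pm i\lambda\beta|.
\end{equation}
Moreover $|\alpha+\beta v|/[\alpha+\beta v]=|1+\zeta\omega|/|1-\omega|$ for some $|\zeta|\le1$. So the moments of order $\pm1/2$ of this ratio are bounded uniformly in $\alpha,\beta$.

Let $Q\not\equiv0$ be affine in each of $v_1,\dots,v_k$, and let $Y_j=\Ex(\log|Q|\mid v_1,\dots,v_j)$. Then $Y_j-Y_{j-1}$ is an average of logarithms of such ratios. By convexity, $\Ex_{v_j}\ee^{\pm(Y_j-Y_{j-1})/2}\le C$. Therefore $\Ex(|Q|/[Q])^{\pm1/2}\le C^k$. The product $f$ involves at most eight such polynomials and $8s=1/2$, so (d) follows from H\"older's inequality.
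\end{proof}

The lemma also holds at energy $E+i\eta$ with $\eta>0$, where $A$ may be infinite, and when some hoppings are deleted from $H_X$. By (c) and H\"older's inequality,
\begin{equation}\label{eq:apriori}
\Ex|f|^{2s}\le C\quad\text{for every product $f$ of at most four entries.}
\end{equation}
Also, for a single entry, any moment of order below $1/2$ is bounded by a constant times a positive power of any other such moment.

\subsection{Joining amplitudes}

\begin{lemma}\label{lem:surgery}
There is an integer $R$ with the following property. Let $X=\Z\times[1,W]$ with $W\ge W_0$, let $|x-y|\le1$, and suppose that $B=X\cap\Lambda_R(x)$ is disordered. For all sites $u,u'$ and every product $Z$ of at most two entries,
\begin{align}
\Ex_B|Z\,G(u,x)G(x,u')|^s&\le C\,\Ex_B|Z\,G(u,u')|^s,\label{eq:splice}\\
\Ex_B|Z\,G(u,x)|^s&\le C\,\Ex_B|Z\,G(u,y)|^s.\label{eq:move}
\end{align}
The transpose of \eqref{eq:move} also holds.
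\end{lemma}

\begin{proof}
\textbf{1.} Let $z\in B$, $G'=G^{\{z\}}$, $w=v_z+i\lambda$ and $\gamma=G'(z,z)$. Then
\[
G(u,u')=G'(u,u')-\frac{w\,G'(u,z)G'(z,u')}{1+w\gamma},\quad
G(u,z)=\frac{G'(u,z)}{1+w\gamma},\quad G(z,u')=\frac{G'(z,u')}{1+w\gamma}.
\]
By unitarity $|1+2i\lambda\gamma|\le1$. So \eqref{eq:affine} gives $[1+w\gamma]_{\{z\}}=1$ and
\begin{align*}
[G(u,u')]_{\{z\}}&=\max\big(|G'(u,u')|,\ |(1+2i\lambda\gamma)G'(u,u')-2i\lambda G'(u,z)G'(z,u')|\big)\\
&\ge\lambda|G'(u,z)G'(z,u')|.
\end{align*}
Taking geometric means over the rest of $B$, we obtain
\begin{equation}\label{eq:triangle}
[G(u,u')]_B\ge\lambda\,[G(u,z)]_B\,[G(z,u')]_B,\qquad z\in B.
\end{equation}

\textbf{2.} Suppose $z'\ne z$, $H_0(z',z)\ne0$ and $X\cap\Lambda_3(z)\subset B$. We claim that $[G(z',z)]_B\ge c$. Set all potentials in $B$ equal to $-iM$, with $M\ge\lambda$ large. Then $\|\1_BG\1_B\|\le1/M$, whatever the other potentials. The equation for $\psi=G\delta_z$ gives $\psi=i\delta_z/M+O(M^{-2})$ on $\Lambda_2(z)$. Using it again at $z'$ gives
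\[
\psi(z')=H_0(z',z)M^{-2}+O(M^{-3}).
\]
Fix $M$ so that $|\psi(z')|\ge c$. By Jensen's formula, the geometric mean of $G(z',z)$ over $B$ for Cauchy variables of width $M$ is at least $c$. By \eqref{eq:affine}, changing the width of one variable from $M$ to $\lambda$ changes the geometric means of the numerator and of the denominator by factors at most $M/\lambda$. The claim follows.

\textbf{3.} By \eqref{eq:conn} and periodicity, $x$ and $y$ are joined in $X$ by a bounded number of edges. Choose $R$ so that Step 2 applies to all of them. Then \eqref{eq:triangle} gives $[G(u,y)]_B\ge c[G(u,x)]_B$, and its transpose. Multiply this inequality, or \eqref{eq:triangle}, by $[Z]_B$ and apply parts (d) and (a) of Lemma \ref{lem:avg}.
\end{proof}

\subsection{Absorbing layers}

\begin{lemma}\label{lem:layer}
Let $Y$ be a set of cells and $d\ge3$. Suppose that all sites with $1\le\dist(\cdot,Y)\le d$ are absorbing. Let $y\in Y$, let $\psi$ be $G\delta_y$ or $G^*\delta_y$, and set $\mu_k=\sum_{\dist(x,Y)>k}|\Pi\psi(x)|^2$. Then
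\begin{equation}\label{eq:layer}
\mu_0\le C\sum_{\dist(x,Y)=1}|\psi(x)|^2,\qquad \mu_k\le C\ee^{-ck}|G(y,y)|\quad(0\le k\le d).
\end{equation}
If $G'$ belongs to a system that coincides with the first within distance $d$ of $Y$, then
\begin{equation}\label{eq:compare}
|G(x,y)-G'(x,y)|\le C\ee^{-cd}\,|G'(x,x)G(y,y)|^{1/2},\qquad x,y\in Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $a_k^2=\mu_{k-1}-\mu_k$. For $1\le k<d$, pair the equation for $\psi$ with $\1_{\dist>k}\psi$ and take imaginary parts. This gives $\lambda\mu_k\le Ca_ka_{k+1}\le Ca_k\sqrt{\mu_k}$. Hence $\mu_k\le C(\mu_{k-1}-\mu_k)$. Since $\mu_0\le|G(y,y)|/\lambda$ by \eqref{eq:ward}, both bounds in \eqref{eq:layer} follow.

For $\chi=\1_{\dist<d}$ we have $G'\chi-\chi G=G'[\chi,H_X]G$. The commutator is supported at distances $d-1$ and $d$ from $Y$. So \eqref{eq:compare} follows from \eqref{eq:layer}.
\end{proof}

The next lemma says that small transmission between two sets stays small when the sets themselves are modified.

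\begin{lemma}\label{lem:screen}
Let $U_-,U_+$ be disjoint finite sets of absorbing sites in a system with Green function $G'$. Let $G$ be obtained by making some sites of $U_\pm$ disordered, and by deleting some hoppings inside $U_-$ or inside $U_+$. For $a\in U_-$ and $b\in U_+$,
\[
\Ex|G(b,a)|^s\le C|U_-|^2|U_+|^2\max_{a'\in U_-,\,b'\in U_+}\big(\Ex|G'(b',a')|^2\big)^{s/2}.
\]
\end{lemma}

\begin{proof}
Let $w_\pm$ be the perturbations on $U_\pm$, and let $G''$ be the Green function with only $w_-$ added. Two resolvent identities give
\[
\1_{U_+}G\1_{U_-}=\1_{U_+}(1-Gw_+)\,\big(\1_{U_+}G'\1_{U_-}\big)\,(1-w_-G'')\1_{U_-}.
\]
The entries of $G$, $G''$ and $w_\pm$ have bounded moments of order $1/2$. Expand the product and apply H\"older's inequality.
\end{proof}

\subsection{The reflection martingale}

Let $X$ be the horizontal strip or the bent guide, and let $A\subset\{x_1\ge1\}$ be a finite set of cells. Put $\Pi'=\Pi-\1_\LL$ and
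\[
T(A)\defeq4\lambda^2\|\Pi'G\1_\LL\|_\HS^2,\qquad \CC_j\defeq X\cap\{x_1=j\}.
\]
Let $g$ be the Green function of the absorbing half-strip $X\cap\{x_1\le-1\}$. Define
\[
\Gamma\defeq\1_{\CC_0}\big(\lambda+H_X(\Im g)H_X\big)\1_{\CC_0},\qquad
r(A)\defeq1+2i\,\Gamma^{1/2}G\,\Gamma^{1/2}\quad\text{on }\ell^2(\CC_0).
\]
Eliminating the half-strip shows that $\lambda G^*\1_\LL G=G^*\Gamma G$ and $\lambda G\1_\LL G^*=G\Gamma G^*$ on $\{x_1\ge0\}$. With \eqref{eq:ward} and cyclicity of the trace, this gives
\begin{equation}\label{eq:Tr}
T(A)=4\tr(\Gamma\Im G)-4\tr(\Gamma G^*\Gamma G)=mW-\|r(A)\|_\HS^2=4\lambda^2\|\1_\LL G\Pi'\|_\HS^2.
\end{equation}
In particular $0\le T(A)\le mW$. By Lemma \ref{lem:avg}(b), $r(A)$ is a martingale as $A$ increases, so $\Ex\,T(A)$ is nonincreasing in $A$. Let $\partial A$ be the set of sites at distance $1$ from $A\cup\LL$. By \eqref{eq:layer},
\begin{equation}\label{eq:Tbdry}
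T(A)\le C\sum_{e\in\CC_0}\sum_{x\in\partial A}|G(x,e)|^2,
\end{equation}
and by \eqref{eq:Tr} the transpose holds as well.

In the strip, set $A_n=[1,n]\times[1,W]$, and write $G_n$ and $T_n$ for the corresponding Green function and conductance. A \emph{window} is an interval $(j,j']$ of positive integers.

\begin{lemma}\label{lem:quiet}
Let $\mathcal P$ be a finite set of pairs of sites of the strip. Among any $N$ consecutive windows there is one, $I=(j,j']$, with the following properties, where $\delta=(|\mathcal P|+W)/N$.
\begin{itemize}
\item[(a)] If $A_j\subset A\subset A_{j'}$, then $\Ex|T(A)-T_j|\le C\sqrt{W\delta}$.
\item[(b)] If $(u,u')\in\mathcal P$, $n\in I$ and $x_1,y_1\in(j+R,n-R]$, then
\[
\Ex|G_n(u,x)G_n(y,u')|^s\le C^{1+|x-y|}\,\delta^{s/2}.
\]
\end{itemize}
\end{lemma}

We call such a window \emph{quiet for $\mathcal P$}. It is deterministic.

\begin{proof}
Consider $r(A_n)$ together with the numbers
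\[
F_n=(i+\langle\xi,G_n\xi\rangle)^{-1},\qquad \xi=\delta_u+i^k\delta_{u'},\quad(u,u')\in\mathcal P,\quad0\le k\le3.
\]
They form a vector-valued martingale whose squared norm is at most $mW+4|\mathcal P|$. Its increments are orthogonal, so the mean square increment over one of the windows is at most $C\delta$. The same bound then holds for the increment from $A_j$ to any $A\subset A_{j'}$ containing $A_j$. Now (a) follows from \eqref{eq:Tr}.

By \eqref{eq:move}, it suffices to prove (b) for $x=y$. As a function of $\omega=\omega_x$, $F_n$ has the form $\alpha_0+\alpha\omega/(1-\beta\omega)$ with $|\beta|\le1$. Its variance in $\omega$ is at least $|\alpha|^2$. Since $F_j$ does not depend on $v_x$, we get $\Ex|\alpha|^2\le C\delta$. Also $|\partial_{v_x}F_n|\le C|\alpha||1-\beta\omega|^{-2}$, so $\Ex|\partial_{v_x}F_n|^{2s}\le C\delta^s$. By Cauchy--Schwarz and Lemma \ref{lem:avg}(c),
\[
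\Ex|\partial_{v_x}\langle\xi,G_n\xi\rangle|^s=\Ex|F_n^{-2}\partial_{v_x}F_n|^s\le C\delta^{s/2}.
\]
We conclude by polarization, since $\partial_{v_x}G_n(u,u')=-G_n(u,x)G_n(x,u')$.
\end{proof}

\section{The bulk: localization or crossings}\label{sec:bulk}

\subsection{A finite-volume criterion}

For a box $\Lambda\subset X$, let $g_\Lambda$ be the Green function of $(\Lambda,A\cap\Lambda)$. Take $\Lambda=\Lambda_n(0)$ fully disordered, at energy $E+i\eta$. Let $\beta_n(\eta)$ be the maximum of $\Ex|g_\Lambda(o,u)|^{2s}$ and $\Ex|g_\Lambda(u,o)|^{2s}$ over sites with $|o|=0$ and $|u|=n$. The following is a version of the criterion of \cite{ASFH01}.

\begin{lemma}\label{lem:fv}
Consider a system at energy $E+i\eta$, $\eta\ge0$. If $\Lambda_{n+1}(x)\subset X$ and $|x-y|>n$, then
\[
\Ex|G(x,y)|^s\le C_0\,n^3\beta_n(\eta)^{1/2}\max_{|z-x|\le n+1}\Ex|G(z,y)|^s,
\]
and the transpose holds. The constant $C_0$ does not depend on $n$, $\eta$ or the system.
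\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_n(x)$ and $B=A\cap\Lambda_{n+1}(x)$. Then
\begin{align}
G(x,y)&=-\sum_{u\in\Lambda,\ u'\notin\Lambda}g_\Lambda(x,u)H_0(u,u')G(u',y),\label{eq:geom}\\
G(u',y)&=G^B(u',y)-\sum_{z\in B}G(u',z)(v_z+i\lambda)G^B(z,y).\notag
\end{align}
Together these give $O(n^3)$ terms. The factors $G^B$ do not depend on the variables in $B$. Average over $B$ with H\"older's inequality and Lemma \ref{lem:avg}(c). By Lemma \ref{lem:avg}(a), $\Ex|g_\Lambda(x,u)|^{2s}\le\beta_n(\eta)$ even if part of $\Lambda$ is absorbing, and $\Ex|G^B(z,y)|^s\le\Ex|G(z,y)|^s$.
\end{proof}

\begin{corollary}\label{cor:fv}
If $E$ lies in a mobility gap, then $\beta_n(\eta)\le C\ee^{-cn}$ for all $\eta\ge0$. Otherwise $\beta_n(0)\ge cn^{-6}$ for all $n$.
\end{corollary}

\begin{proof}
For any system on $\Z^2$ in which $\Lambda$ is disordered,
\begin{equation}\label{eq:geom2}
g_\Lambda(u,o)=G(u,o)+\sum_{u'\in\Lambda,\ b\notin\Lambda}g_\Lambda(u,u')H_0(u',b)G(b,o).
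\end{equation}
Apply this and its transpose with $G=(H-E-i\eta)^{-1}$. The first claim follows from \eqref{eq:mob} and H\"older's inequality, with Fatou's lemma at $\eta=0$.

Conversely, suppose $C_0n^3\beta_n(0)^{1/2}<1/2$ for some $n$. By uniform integrability $\beta_n$ is continuous, so this persists for $0\le\eta\le\eta_0$, with $\eta_0>0$. Iterating Lemma \ref{lem:fv} gives \eqref{eq:mob} for $\eta\le\eta_0$. The Combes--Thomas estimate gives it for $\eta\ge\eta_0$.
\end{proof}

\subsection{Crossings}

For a finite set $Q$ of cells, let $G_Q$ be the Green function of $(\Z^2,Q)$.

\begin{definition}
Fix $\kappa>0$. An \emph{upward crossing of height $h$} consists of a rectangle $Q\subset\Z\times[1,h]$ and sites $a,b$ such that
\[
-\kappa\log W\le a_2\le0,\qquad h<b_2\le h+\kappa\log W,\qquad \operatorname{diam}(Q\cup\{a,b\})\le W^\kappa,
\]
and $\Ex|G_Q(b,a)|^2\ge W^{-\kappa}$. A \emph{downward crossing} is defined in the same way with $G_Q(a,b)$.
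\end{definition}

\begin{proposition}\label{prop:cross}
Suppose that $E$ is not in a mobility gap. There is $\kappa\ge1$ such that, for each large $W$, after possibly exchanging the two coordinates, upward and downward crossings exist for every height $h\in[\kappa\log W,W]$.
\end{proposition}

\begin{proof}
The constants $C$ in this proof do not depend on $\kappa$.

\textbf{1.} Let $n=W+1$ and $\Lambda=\Lambda_n(0)$. Apply Corollary \ref{cor:fv}, and \eqref{eq:geom2} with $G=G_\Lambda$. We find sites with $|o|=0$, $|b_0|\in\{n,n+1\}$ and $\Ex|G_\Lambda(b_0,o)|^s\ge W^{-C}$. After exchanging or reflecting coordinates, $b_0$ lies above row $W$. Reflection is harmless, because the conclusion is symmetric.

Let $Q=\Lambda\cap\{1\le x_2\le h\}$. Apply Lemma \ref{lem:screen} to $G'=G_Q$, with $U_-=\Lambda\cap\{x_2\le0\}$ and $U_+=(\Lambda\cap\{x_2>h\})\cup\{b_0\}$. This gives $a\in U_-$ and $b\in U_+$ with $\Ex|G_Q(b,a)|^2\ge W^{-C}$.

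By \eqref{eq:layer}, $b$ lies within distance $C\log W$ of $Q\cup\{a\}$, and $a$ lies within distance $C\log W$ of $Q\cup\{b\}$. But $|a-b|>\kappa\log W$. So for $\kappa$ large, both lie within distance $C\log W$ of $Q$, and we have an upward crossing.

\textbf{2.} Let $Q'=[-\ell,\ell]\times[1,h]$ with $\ell\ge W^2$, and let $X$ be its $W$-neighborhood. Let $G$ be the Green function of $(X,Q')$. At least $\ell$ horizontal translates of $Q$ fit in $Q'$. By Lemma \ref{lem:avg}(a) and \eqref{eq:compare}, the corresponding translates of $(b,a)$ satisfy $\Ex|G(b,a)|^2\ge W^{-C}$.

The squared moduli of the entries of a finite unitary matrix form a doubly stochastic matrix. So the total flux out of $X\cap\{x_2\le0\}$ equals the total flux into it. There are at most $2mW^2$ absorbing sites in rows $1$ to $h$. Therefore
\[
4\lambda^2\sum_{a_2\le0,\ b_2>h}\Ex|G(a,b)|^2\ \ge\ 4\lambda^2\sum_{a_2\le0,\ b_2>h}\Ex|G(b,a)|^2-2mW^2\ \ge\ \ell\,W^{-C}-2mW^2.
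\]
Take for $\ell$ a fixed power of $W$ making the right side at least $1$. Then some pair satisfies $\Ex|G(a,b)|^2\ge W^{-C}$. As in Step 1, both sites lie within distance $C\log W$ of $Q'$. By \eqref{eq:compare} we may replace $G$ by $G_{Q'}$. For $\kappa$ large, this is a downward crossing.
\end{proof}

\section{Backscattering outside mobility gaps}\label{sec:back}

In this section $X=\Z\times[1,W]$. We assume that upward and downward crossings exist for all heights in $[\kappa\log W,W]$.

\begin{proposition}\label{prop:key}
For each $K$ there is $K'$ such that $\Ex\,T_L\le W^{-K}$ for $L=W^{K'}$ and $W$ large.
\end{proposition}

\subsection{Steering a wave to the edge}

Let $\sigma=\lceil W^{\kappa+1}\rceil$ and $\ell_1=\sigma(W+1)$. Define the staircase
\[
S_j\defeq\{x\in X:1\le x_1\le j+\sigma(W+1-x_2)\},\qquad A_j\subset S_j\subset A_{j+\ell_1}.
\]
Its steps are long enough that a crossing fits above any point of $\partial S_j$. We write $G_{S_j}$ for the Green function of $(X,S_j)$.

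\begin{lemma}\label{lem:steer}
For each $K$ there is $K'$ such that the following holds for large $W$ and all $j\ge0$. Let $\EE$ be an event determined by the potential on $A_j$. Let $f(G)$ be either $1$ or an entry between two sites of $\LL\cup A_j$. Suppose that
\[
\Ex\big(\1_\EE\,|f(G_{S_j})|^s\,T(S_j)^{s/2}\big)\ge W^{-K}.
\]
Then there are $e\in\CC_0$ and a site $b$, with $b_2=W$ and $j+W<b_1<j+\ell_1-W$, such that
\[
\Ex\big(\1_\EE\,|f(G_n)\,G_n(b,e)|^s\big)\ge W^{-K'}\qquad\text{for all }n\ge j+\ell_1.
\]
The same holds, for another pair $(e,b)$, with $G_n(e,b)$ in place of $G_n(b,e)$.
\end{lemma}

\begin{proof}
\textbf{1.} The set $\partial S_j$ has polynomial size. By \eqref{eq:Tbdry}, there are $e\in\CC_0$ and $x\in\partial S_j$ with
\begin{equation}\label{eq:exit}
\Ex\big(\1_\EE|f(G_{S_j})\,G_{S_j}(x,e)|^s\big)\ge W^{-K_0},
\end{equation}
where $K_0$ depends only on $K$ and $\kappa$. Let $d=\lceil M\log W\rceil$, with $M\ge\kappa$ chosen below, and let $h=W-x_2-6d$.

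Suppose first that $h<\kappa\log W$. By Lemma \ref{lem:avg}(a), \eqref{eq:exit} holds for $G_n$ as well. We move $x$ to the top row by at most $7d$ applications of \eqref{eq:move}. The event $\EE$ does not depend on the resampled variables, and the loss $C^{7d}$ is a power of $W$. This proves the lemma in this case.

\textbf{2.} Otherwise, take an upward crossing $(Q,a,b_0)$ of height $h$. Translate it so that $Q$ lies in the rows $(x_2+3d,W-3d]$ and $a_1=x_1$. Then $Q\cup\{a,b_0\}$ lies in the rows $[x_2+2d,W-2d]$. In the rows above $x$, the staircase ends at least $\sigma$ columns to the left of $x$. So $Q\cup\{a,b_0\}$ is at distance more than $d$ from $\LL\cup S_j\cup\{x\}$ and from $\Z^2\setminus X$.

The variable $G_Q(b_0,a)$ is bounded by $1/\lambda$ and is independent of the potential on $S_j$. Hence
\[
\Ex\big(\1_\EE|f(G_{S_j})\,G_{S_j}(x,e)\,G_Q(b_0,a)|^s\big)\ge cW^{-K_0-\kappa}.
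\]
By \eqref{eq:compare} and H\"older's inequality, we can replace all three Green functions by that of $(X,S_j\cup Q)$, with an error $C\ee^{-cd}$. Choose $M$ so that this error is less than half the right side. Lemma \ref{lem:avg}(a) then gives
\[
\Ex\big(\1_\EE|f(G_n)\,G_n(b_0,a)\,G_n(x,e)|^s\big)\ge cW^{-K_0-\kappa}.
\]
Now move $x$ to $a$ by \eqref{eq:move}, join the two amplitudes at $a$ by \eqref{eq:splice}, and move $b_0$ to a site $b$ above it in the top row. The loss is at most $C^{6d+1}$, a power of $W$.

For the last assertion, use the transpose of \eqref{eq:Tbdry} and a downward crossing.
\end{proof}

\subsection{Paths of influential cells}

The influence of a cell $z$ on the amplitude $G(u,u')$ is
\[
\pi_{u,u'}(z)\defeq\max\big\{|G(u,x)G(y,u')|:\ |x-z|\le1,\ |y-z|\le1\big\}.
\]
A \emph{path} is a sequence of cells in which consecutive cells are at distance $1$.

\begin{lemma}\label{lem:path}
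There is $c_0>0$ with the following property. Let $\Omega=\{z\in X:k<z_1<k'\}$, $u\in\Omega$, $u'\notin\Omega$ and $|G(u,u')|\ge\tau>0$. Suppose that the sum of $\pi_{u,u'}$ over one of the columns $\CC_k,\CC_{k'}$ is at most $c_0\tau$. Then there is a path in $\Omega$, from the cell of $u$ to a cell adjacent to the other column, along which $\pi_{u,u'}\ge c_0\tau/|\Omega|$.
\end{lemma}

\begin{proof}
If $U\subset\Omega$ is a set of cells containing $u$, then \eqref{eq:ward} gives $G(u,u')=(G[H_X,\1_U]G)(u,u')$. Taking $U$ to be the cell of $u$ shows that this cell has influence at least $\tau/C$. In general we get
\[
\tau\le C\sum_{\dist(z,U)=1}\pi_{u,u'}(z).
\]
Let $U$ be the path component of $u$ in $\{z\in\Omega:\pi_{u,u'}(z)\ge c_0\tau/|\Omega|\}$. If $U$ were not adjacent to the other column, the right side would be at most $2Cc_0\tau$. This is impossible for small $c_0$.
\end{proof}

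\subsection{Proof of Proposition \ref{prop:key}}

We will choose integers $K_1,K_2,K_3,K_4$ in this order, each large in terms of $K$, $\kappa$ and the previous ones. Set
\[
\varepsilon=W^{-K},\qquad q=W^{-K_1},\qquad \ell_2=W^{K_2},\qquad \ell_3=W^{K_3},\qquad L=W^{K_4}.
\]
Suppose, for a contradiction, that $\Ex\,T_L>\varepsilon$.

\textbf{1.} By Lemma \ref{lem:quiet}, there is a window $I_3=(k,k+\ell_3]\subset(\ell_3,L]$ that is quiet for $\CC_0\times\CC_0$. Inside it there is a window $I_2=(j,j+\ell_2]$ that is quiet for the pairs $(e',x)$ with $e'\in\CC_0$ and $|x_1-k|\le1$. Their parameters satisfy
\[
\delta_3\le CW^2\ell_3/L,\qquad \delta_2\le CW^2\ell_2/\ell_3.
\]
Let $\EE=\{T_k\ge\varepsilon/2\}$. Since $\Ex\,T_k>\varepsilon$ and $T_k\le mW$, we have $\Pp(\EE)\ge\varepsilon/(2mW)$. By Lemma \ref{lem:quiet}(a),
\begin{equation}\label{eq:persist}
\Pp\big(\EE\cap\{T(A)<\varepsilon/4\}\big)\le C\varepsilon^{-1}\sqrt{W\delta_3}\qquad\text{for }A_k\subset A\subset A_{k+\ell_3}.
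\end{equation}
Taking $K_4-K_3$ large makes this smaller than any given power of $W$.

\textbf{2.} Apply the last assertion of Lemma \ref{lem:steer} at $j$, with $f=1$. Its hypothesis holds by \eqref{eq:persist}. We obtain $e'\in\CC_0$ and a site $b'$ in the top row such that $\Ex(\1_\EE|G_{j+\ell_1}(e',b')|^s)$ is at least a power of $W$. By Lemma \ref{lem:avg}(a), the same bound holds for the staircase $S_{j+\ell_1}$.

By \eqref{eq:persist}, \eqref{eq:apriori} and Cauchy--Schwarz, we may now apply Lemma \ref{lem:steer} at $j+\ell_1$, with $f(G)=G(e',b')$. We obtain $e\in\CC_0$ and a site $b$ in the top row, with
\[
j+W<b'_1<b_1<j+2\ell_1-W,
\]
such that $\Ex|G_n(e',b')G_n(b,e)|^s$ is at least a power of $W$ for all $n\ge j+2\ell_1$. This power does not depend on $K_2,K_3,K_4$. By the Paley--Zygmund inequality, \eqref{eq:apriori} and Lemma \ref{lem:avg}(c), we can fix $K_1\ge1$ so that
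\begin{equation}\label{eq:event}
\Pp\big(|G_n(e',b')|\ge q\ \text{ and }\ |G_n(b,e)|\ge q\big)\ge q,\qquad n\ge j+2\ell_1.
\end{equation}

\textbf{3.} Choose a third window $I_1=(n-2R-3,n]\subset(j+2\ell_1,j+\ell_2]$ that is quiet for the single pair $(b,e)$. Its parameter is $\delta_1\le CW/\ell_2$. From now on
\[
G=G_n,\qquad k'=n-R-1,\qquad \Omega=\{z\in X:k<z_1<k'\},\qquad \theta=c_0q^2/(mW\ell_3).
\]
Lemma \ref{lem:quiet}(b), applied to $I_1$, $I_2$ and $I_3$, gives
\begin{align}
\Ex|G(b,x)G(y,e)|^s&\le C\delta_1^{s/2}&&\text{if }|x_1-k'|,|y_1-k'|\le1,\ |x-y|\le2,\label{eq:q1}\\
\Ex|G(e',b')G(b',x)|^s&\le C\delta_2^{s/2}&&\text{if }|x_1-k|\le1,\label{eq:q2}\\
\Ex|G(e',b')G(b',e'')|^s&\le C\delta_3^{s/2}&&\text{if }e''\in\CC_0.\label{eq:q3}
\end{align}
By Lemma \ref{lem:surgery}, the last bound with $e''=e$ implies
\begin{equation}\label{eq:q4}
\Ex|G(e',b')G(b',x)G(y,e)|^s\le C\delta_3^{s/2}\qquad\text{if }x_1,y_1\in[k,k'],\ |x-y|\le3.
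\end{equation}

We now use Markov's inequality and union bounds, so that each of the following statements fails with probability at most $q/5$.
\begin{itemize}
\item[(i)] The sum of $\pi_{b,e}$ over $\CC_{k'}$ is at most $q^3$. This follows from \eqref{eq:q1} if $K_2$ is large.
\item[(ii)] For every $u\in\CC_{n+1}$, the sum of $|G(e',b')|\,\pi_{b',u}$ over $\CC_k$ is at most $q^4$. This follows from \eqref{eq:q2} and Lemma \ref{lem:avg}(c) if $K_3$ is large. Only $O(W^2)$ terms are involved.
\item[(iii)] $|G(b,x)|$ and $|G(x,u)|$ are at most $W^{M}$ for all $x_1\in[k,k']$ and $u\in\CC_{n+1}$. By Lemma \ref{lem:avg}(c), this holds with $M$ depending only on $K_1$ and $K_3$.
\item[(iv)] All products in \eqref{eq:q3} and \eqref{eq:q4} are at most $q^3\theta^2W^{-2M}$ in modulus. This holds if $K_4$ is large, because the number of these products is $O(W\ell_3)$.
\end{itemize}
So there is a realization of the potential for which (i)--(iv) and the event in \eqref{eq:event} all hold. We fix it.

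\textbf{4.} By \eqref{eq:ward} and \eqref{eq:layer},
\[
q^2\le|G(e',b')|^2\le\|\Pi G\delta_{b'}\|^2=\|\Pi G^*\delta_{b'}\|^2\le C\sum_{u\in\CC_0\cup\CC_{n+1}}|G(b',u)|^2.
\]
As $q\le1/W$, some $u$ in this sum has $|G(b',u)|>q^2$. By (iv) it cannot lie in $\CC_0$. So $u\in\CC_{n+1}$.

Apply Lemma \ref{lem:path} twice, with $\tau=q^2$. By (i), there is a path from $b$ to the left side of $\Omega$ on which $\pi_{b,e}\ge\theta$. By (ii), there is a path from $b'$ to the right side of $\Omega$ on which $\pi_{b',u}\ge\theta$. Both $b'$ and $b$ lie on the top side of the rectangle $\Omega$, and $b'$ is to the left of $b$. The two polygonal curves therefore intersect, so the paths contain cells at distance at most $1$ from each other.

By (iii), there are sites $x,y$ with $x_1,y_1\in[k,k']$ and $|x-y|\le3$, such that $|G(b',x)|\ge\theta W^{-M}$ and $|G(y,e)|\ge\theta W^{-M}$. Then
\[
|G(e',b')G(b',x)G(y,e)|\ge q\theta^2W^{-2M},
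\]
which contradicts (iv). This proves the proposition with $K'=K_4$. \qed

\section{Edge transport in a mobility gap}\label{sec:gap}

In this section $E$ lies in a mobility gap. The guide is either the bent one, or the horizontal bar, for which we set $t(x)=x_2$. Let $\LL^+,\RR^+$ be the parts of the leads where $t>W/2$, and let $\LL^-,\RR^-$ be the remaining parts. Define
\[
\tau_\pm^\to\defeq4\lambda^2\|\1_\RR G\1_{\LL^\pm}\|_\HS^2,\qquad
\tau_\pm^\leftarrow\defeq4\lambda^2\|\1_\LL G\1_{\RR^\pm}\|_\HS^2.
\]
By \eqref{eq:Tr}, $T=\tau_-^\to+\tau_+^\to=\tau_-^\leftarrow+\tau_+^\leftarrow$.

\subsection{A current identity}

\begin{proposition}\label{prop:index}
There is $c>0$ such that, for large $W$ and $4W\le L\le\ee^{cW}$, with probability at least $1-\ee^{-cW}$,
\begin{equation}\label{eq:index}
T=|\nu|+\min(\tau_-^\to,\tau_-^\leftarrow)+\min(\tau_+^\to,\tau_+^\leftarrow)+O(\ee^{-cW}).
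\end{equation}
\end{proposition}

\begin{proof}
It suffices to show that $\tau_+^\to-\tau_+^\leftarrow=-\nu+O(\ee^{-cW})$. Let $n=\lfloor W/100\rfloor$ and $\rho=\ee^{\alpha n}$, with $\alpha>0$ small. We write $\approx$ for equality up to $O(\rho^{-5})$. Green functions at energy $E+i\eta$ are denoted $G(\eta)$ and $g_\Lambda(\eta)$.

\textbf{1.} If $\alpha$ and then $c$ are small, the following holds outside an event of exponentially small probability. For all $\eta\ge0$, all boxes $\Lambda=\Lambda_n(x)\subset X$ and all $|u-x|=n$,
\begin{equation}\label{eq:good}
\|G(\eta)\|,\ \|g_\Lambda(\eta)\|\le\frac{\rho}{1+\eta},\qquad
|g_\Lambda(\eta)(x,u)|,\ |g_\Lambda(\eta)(u,x)|\le\frac{\rho^{-20}}{1+\eta}.
\end{equation}
Indeed, the Combes--Thomas estimate handles the boxes contained in a lead, and all $\eta\ge1$. There are $O(LW)$ other boxes. At $\eta=0$, the norm bounds follow from Lemma \ref{lem:avg}(c), after eliminating the leads. They extend to $\eta>0$ because $\|G(\eta)\|\le\min(2\|G(0)\|,1/\eta)$, and likewise for $g_\Lambda$. For the entries, apply Corollary \ref{cor:fv} and Lemma \ref{lem:avg}(a) on a grid of mesh $\rho^{-23}$ in $[0,1]$, and use $\|\partial_\eta g_\Lambda\|\le\rho^2$.

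Call $\{t\le2n\}$ and $\{t>W-2n\}$ the two \emph{edge zones}. We claim that
\begin{equation}\label{eq:sep}
\|\1_UG(\eta)\1_{U'}\|\le\frac{\rho^{-18}}{1+\eta}
\end{equation}
whenever $\dist(U,U')>n$ and no edge zone meets both $U$ and $U'$. If one of the sets avoids both zones, this follows from \eqref{eq:geom} or its transpose, and Schur's test. If the sets lie in opposite zones, apply \eqref{eq:ward} with $\chi=\1_{t>W/2}$ to reduce to the first case. The general case follows by splitting the sets.

\textbf{2.} Let $\chi_1=\1_{x_1>L/2}$, $\chi_2=\1_{t>W/2}$ and $J_i=[H_X,\chi_i]$. The operator $J_1$ is supported on two columns, at distance at least $W$ from the leads, and has rank $O(W)$. For $\psi_a=G\delta_a$, conservation of current gives
\begin{equation}\label{eq:flux}
\langle\psi_a,J_1\psi_a\rangle=-2i\lambda\|\1_\RR\psi_a\|^2\ \ (a\in\LL),\qquad
\langle\psi_a,J_1\psi_a\rangle=2i\lambda\|\1_\LL\psi_a\|^2\ \ (a\in\RR).
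\end{equation}
By \eqref{eq:ward}, $\tr(\Im G\,J_1\chi_2)=\lambda\sum_{a\in\LL\cup\RR}\langle\psi_a,J_1\chi_2\psi_a\rangle$. By \eqref{eq:sep}, we may replace $\chi_2$ by $1$ for $a\in\LL^+\cup\RR^+$, and by $0$ for the other $a$. Thus
\begin{equation}\label{eq:step2}
\tau_+^\to-\tau_+^\leftarrow\approx\tr\big((G-G^*)J_1\chi_2\big).
\end{equation}

Set $\Phi(G)=\tr(GJ_1GJ_2G)$. Since $\partial_\eta G=iG^2$, \eqref{eq:ward} gives
\[
\partial_\eta\tr(GJ_1\chi_2)=i\tr(GJ_1\chi_2G)=i\tr([\chi_1,G]\chi_2)+i\Phi(G)=i\Phi(G),
\]
because $[\chi_1,G]$ has finite rank and zero diagonal. The same holds for $G^*$, with $-i$ in place of $i$. Integrating in $\eta$,
\begin{equation}\label{eq:step3}
\tr\big((G-G^*)J_1\chi_2\big)=-i\int_0^\infty\big(\Phi(G(\eta))+\Phi(G(\eta)^*)\big)\,d\eta.
\end{equation}

\textbf{3.} Let $x_*=(\lfloor L/2\rfloor,\lfloor W/2\rfloor)$ and $\Lambda_*=\Lambda_{20n}(x_*)$. Extend $V|_{\Lambda_*}$ periodically to $\Z^2$, and add it to $H_0$. Call the result $H^\sharp$, with resolvent $G^\sharp(\eta)$. Each box of radius $n$ in this medium carries independent potentials, and there are $O(n^2)$ such boxes up to periodicity. So we may assume that \eqref{eq:good} holds for all of them, and that its norm bound holds for $g_{\Lambda_*}$.

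Solve the equation $(H^\sharp-E-i\eta)\psi=\varphi$ in the box around each site. This gives $\|\psi\|\le Cn\rho(1+\eta)^{-1}\|\varphi\|+\frac12\|\psi\|$. Hence $E$ lies in a spectral gap of $H^\sharp$, and $\|G^\sharp(\eta)\|\le\rho^2/(1+\eta)$. Iterating \eqref{eq:geom},
\begin{equation}\label{eq:sharp}
|G^\sharp(\eta)(x,y)|\le\rho^2(1+\eta)^{-2}\rho^{-19\lfloor|x-y|/(n+1)\rfloor},\qquad|x-y|>n.
\end{equation}

On $\Z^2$, define $\Phi$ with $\chi_2=\1_{x_2>W/2}$. By \eqref{eq:sep} and \eqref{eq:sharp}, in both $\Phi(G)$ and $\Phi(G^\sharp)$ we may restrict $J_1,J_2$ to $\Lambda_{3n}(x_*)$, and then the Green functions to $\Lambda_{5n}(x_*)$. There, by the resolvent identity, both Green functions differ from $g_{\Lambda_*}$ by $O(\rho^{-15}/(1+\eta))$ in norm. The total error is $O(\rho^{-5}(1+\eta)^{-3})$. With \eqref{eq:step2} and \eqref{eq:step3},
\begin{equation}\label{eq:step4}
\tau_+^\to-\tau_+^\leftarrow\approx-i\int_\R\Phi(G^\sharp(\eta))\,d\eta.
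\end{equation}

\textbf{4.} We recall why $i\int_\R\Phi(G^\sharp)\,d\eta$ is the Chern number $\nu^\sharp$ of $P^\sharp=\1_{(-\infty,E)}(H^\sharp)$. If $\chi_2$ is changed by the indicator $\chi$ of a row, then $\Phi$ changes by $\tr(G^\sharp J_1[\chi,G^\sharp])=-i\partial_\eta\tr(G^\sharp J_1\chi)$. This has integral zero. The same is true for $\chi_1$. So we may average over the positions of the two cuts, as we may in \eqref{eq:chern}. The traces become traces per unit area, and $\chi_1,\chi_2$ become the position operators. In each Bloch fiber, a residue computation in an eigenbasis gives
\[
\int_\R\tr\big(G^\sharp\,\partial_1H^\sharp\,G^\sharp\,\partial_2H^\sharp\,G^\sharp\big)\,d\eta=2\pi\tr\big(P^\sharp[\partial_1P^\sharp,\partial_2P^\sharp]\big),
\]
where $\partial_1,\partial_2$ are derivatives in the quasimomentum. This is the desired identity.

\textbf{5.} It remains to see that $\nu^\sharp=\nu$. Center the cuts in \eqref{eq:chern} at $x_*$. The trace is a sum of terms $P(x,y)P(y,z)P(z,x)$ with bounded coefficients, over triples on which neither $\chi_1$ nor $\chi_2$ is constant. Such a triple has diameter at least $\max(|x-x_*|,|y-x_*|,|z-x_*|)-1$. We use the formula
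\[
\1_{(-\infty,E)}(H)=\frac12-\frac1{2\pi}\,\mathrm{p.v.}\!\int_\R(H-E-i\eta)^{-1}d\eta,
\]
and its analogues for $H^\sharp$ and $H|_{\Lambda_*}$. It applies because, by Lemma \ref{lem:avg}(c), $E$ is almost surely not an eigenvalue.

The triples not contained in $\Lambda_{5n}(x_*)$ contribute $O(\ee^{-cn})$. For $P$ this holds in expectation, and for $P^\sharp$ it follows from \eqref{eq:sharp}. On $\Lambda_{5n}(x_*)$, both kernels are exponentially close to that of $\1_{(-\infty,E)}(H|_{\Lambda_*})$. For $P^\sharp$ this follows from \eqref{eq:sharp} and the resolvent identity. For $P$ it holds in expectation. Indeed, let $\Delta$ be the difference of the two resolvent entries. By \eqref{eq:mob} and \eqref{eq:geom2}, $\Ex|\Delta|\le(2/|\eta|)^{1-s}\Ex|\Delta|^s\le C|\eta|^{s-1}\ee^{-cn}$, and for $|\eta|\ge1$ the Combes--Thomas estimate gives $|\Delta|\le C\eta^{-2}\ee^{-cn}$.

So $|\nu^\sharp-\nu|<1$ outside an event of exponentially small probability. Both are integers, hence they are equal.
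\end{proof}

\subsection{Removing the extra channels}

\begin{proposition}\label{prop:extra}
For each $K$ there is $K'$ such that the horizontal bar satisfies $\Ex\,T_L\le|\nu|+W^{-K}$ for $L=W^{K'}$ and $W$ large.
\end{proposition}

\begin{proof}
Choose a window $(\ell-2R-3,\ell]\subset(4W,L]$ that is quiet for $\CC_0\times\CC_0$, with $\delta\le CW^2/L$. Let $G=G_\ell$. Since $\Ex\,T_L\le\Ex\,T_\ell$ and $T_\ell\le mW$, it is enough to show that each minimum in \eqref{eq:index} is $O(W^{-K-1})$ outside an event of probability $O(W^{-K-2})$. We treat the lower edge; the upper edge is the same.

Let $Y$ be the lower half of the two columns $\ell-R-1$ and $\ell-R$. Apply \eqref{eq:flux} to the cut between these columns, and discard the upper half by \eqref{eq:sep}. As $\lambda G\1_\LL G^*=G\Gamma G^*$ there, we get
\[
\tau_-^\to\le C\sum_{x\in Y,\ e\in\CC_0}|G(x,e)|^2+\ee^{-cW}.
\]
By \eqref{eq:sep}, $\tau_-^\leftarrow\approx4\lambda^2\|\1_{\LL^-}G\1_\RR\|_\HS^2$. So the same argument for $G^*$ gives
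\[
\tau_-^\leftarrow\le C\sum_{y\in Y,\ e'\in\CC_0}|G(e',y)|^2+\ee^{-cW}.
\]

By Corollary \ref{cor:fv}, we can iterate Lemma \ref{lem:fv} with a fixed large box, starting from $x\in Y$, until the boxes reach an edge. This gives $\Ex|G(x,e)|^s+\Ex|G(e,x)|^s\le C\ee^{-cx_2}$. Choose $d=\lceil M\log W\rceil$, with $M$ depending on $K$ but not on $K'$, so that the rows above $d$ contribute at most $W^{-K-1}$ to both sums, outside an event of probability $W^{-K-2}$.

The smaller of the two remaining sums is at most their geometric mean, which is at most $\sum|G(e',y)G(x,e)|$. This sum has $O(W^3)$ terms, all with $|x-y|\le d$. By Lemma \ref{lem:quiet}(b), each has $s$-th moment at most $C^{d+1}\delta^{s/2}$. Since $C^d$ is a fixed power of $W$, the claim follows for large $K'$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:straight}]
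\textbf{1.} Suppose that $H$ is a Chern insulator at $E$. By Proposition \ref{prop:extra}, there is a power $L_0$ of $W$ such that both straight bars have mean conductance at most $|\nu|+W^{-2}$ for $L\ge L_0$.

Consider the bent guide with $L\ge L_0+3W$. Making all but its first $L_0$ columns absorbing can only increase the mean conductance. By \eqref{eq:compare} and \eqref{eq:Tr}, the resulting conductance is exponentially close to $T_{L_0}$. So all three guides satisfy $\Ex\,T\le|\nu|+2W^{-2}$. By Proposition \ref{prop:index}, $\Ex(|\nu|-T)_+$ is exponentially small for $L\le\ee^{cW}$. This proves \eqref{eq:a}.

\textbf{2.} Suppose that $H$ is not a Chern insulator at $E$. Then there is a fixed power $L_0=W^{K'}$ such that
\begin{equation}\label{eq:small}
\Ex\,T_{L_0}\le W^{-300}.
\end{equation}
If $E$ lies in a mobility gap, this holds for both bars, by Proposition \ref{prop:extra} with $\nu=0$. Otherwise it holds for at least one bar, by Propositions \ref{prop:cross} and \ref{prop:key}. We describe the horizontal case; in the vertical case, exchange rows and columns.

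Let $g$ be the Green function of the fully disordered rectangle $[0,L_0+1]\times[1,W]$. It is obtained from $G_{L_0}$ by adding disorder and deleting hoppings inside $U_-=\CC_{-1}\cup\CC_0$ and $U_+=\CC_{L_0+1}\cup\CC_{L_0+2}$. By \eqref{eq:small} and Lemma \ref{lem:screen},
\begin{equation}\label{eq:block}
\Ex|g(x,y)|^s\le W^{-3}
\end{equation}
when $x,y$ lie in the two end columns. The order does not matter, since $g$ is selfadjoint.

\textbf{3.} Consider the bar or the bent guide. Suppose that a disordered column separates $x$ from $y$, and let $g_<,g_>$ be the Green functions of the parts containing $x$ and $y$. Then
\[
G(y,x)=\sum g_>(y,u)H_0(u,z)\,G(z,z')\,H_0(z',u')g_<(u',x),
\]
where $z,z'$ lie in the column. There are $O(W^2)$ terms. The functions $g_<$ and $g_>$ are independent of each other and of the column. Averaging over the column by Lemma \ref{lem:avg}(c) gives
\[
\Ex|G(y,x)|^s\le CW^2\,\max_u\Ex|g_>(y,u)|^s\ \max_{u'}\Ex|g_<(u',x)|^s.
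\]

Let $L\ge WL_0$. The guide has a straight disordered piece of length at least $L/2$ in the orientation for which \eqref{eq:small} holds. This is where the bend is used: the bent guide has such a piece in both orientations. In this piece, choose $N+1$ columns spaced $L_0+3$ apart, with $N\ge L/(4L_0)$. Apply the last inequality at each of them, use \eqref{eq:block} for the $N$ rectangles between them, and use Lemma \ref{lem:avg}(c) for the two outer parts. For $x\in\LL$ and $y\in\RR$, we get
\[
\Ex|G(y,x)|^s\le CW^2(C/W)^N.
\]
These entries are bounded by $1/\lambda$. So \eqref{eq:Tbdry} gives $\Ex\,T\le CW^4(C/W)^N$. This implies \eqref{eq:b} with $K=K'+1$, and completes the proof.
\end{proof}

\end{document}
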